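\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
\allowdisplaybreaks

\title[Vortex tubes of any link type]{Rigidly moving vortex tubes of any link type with finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

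\begin{document}

\begin{abstract}
We prove that every knot and link is formed by vortex tubes of a finite energy solution of the three dimensional Euler equations that moves without change of form. The velocity is Lipschitz, and the fluid is irrotational outside finitely many thin tubes: one for each component of the link, and three unknotted auxiliary ones. We first show that any braid is part of a nondegenerate periodic motion of point vortices. Such a motion is then desingularized by small patches in which every particle is periodic, and time is turned into the angle along a large ring. No small divisors appear.
\end{abstract}

\maketitle

\section{Introduction}

We study knotted and linked vortices of permanent form for the incompressible Euler equations
\begin{equation}\label{euler}
\partial_\tau \mathbf u+(\mathbf u\cdot\nabla)\mathbf u+\nabla P=0,\qquad \dv\mathbf u=0,\qquad\text{in }\R\times\R^3.
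\end{equation}
Let $Q_\theta$ be the rotation of angle $\theta$ about the vertical axis. A solution \emph{moves rigidly} if
\begin{equation}\label{rigid}
\mathbf u(\tau,x)=Q_{\kappa\tau}\,u\big(Q_{-\kappa\tau}(x-U\tau e_3)\big)
\end{equation}
for some constants $\kappa$ and $U$. Set $\omega=\curl u$ and $V=Ue_3+\kappa\, e_3\times x$. At $\tau=0$, the first two terms of \eqref{euler} add up to $\omega\times(u-V)+\nabla(\frac12|u|^2-u\cdot V)$. Hence a divergence free Lipschitz field $u$ gives a solution as soon as
\begin{equation}\label{steady}
\omega\times(u-V)=0\quad\text{almost everywhere}.
\end{equation}

Kelvin \cite{Kelvin} and J.~J.~Thomson \cite{Thomson} predicted that thin knotted and linked vortex tubes, surrounded by irrotational fluid at rest at infinity, can move in this way. Their examples were torus knots and links, which Kida \cite{Kida} later found for the binormal flow. For \eqref{euler}, the classical solutions of finite energy are axisymmetric, such as the rings of Fraenkel \cite{Fraenkel} and the flow of Gavrilov \cite{Gavrilov}. Helical filaments \cite{DPMW} have infinite energy.

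Arbitrary topology was reached by Enciso and Peralta-Salas \cite{EP1,EP2}, who realized any link by vortex lines, and then by thin vortex tubes, of a stationary flow in $\R^3$. Their solutions are Beltrami fields. Thus the vorticity fills the whole space, and the energy is necessarily infinite \cite{Nadirashvili}. Stationary flows without continuous symmetries have recently been built inside cylinders and solid tori \cite{DEG,GLT,Landreman}, also with any knot type \cite{EPP}. These are flows in a container. To our knowledge, it was open whether arbitrary knots and links can occur as vortex tubes of a Lipschitz flow of permanent form in $\R^3$ with finite energy, or with compactly supported vorticity. We obtain both properties at once.

\begin{theo}\label{main}
Let $L\subset\R^3$ be any smooth link and $\alpha\in(0,1)$. There exist a link $L'$, made of an isotopic copy of $L$ and three unknotted curves, a closed tubular neighborhood $\cT$ of $L'$ with $C^{1,\alpha}$ boundary, and a divergence free field $u\in L^2(\R^3)\cap W^{1,\infty}(\R^3)$ such that:
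\begin{itemize}
\item[(i)] \eqref{rigid} solves \eqref{euler}, for some nonzero $\kappa$ and $U$;
\item[(ii)] $\omega$ vanishes outside $\cT$, and it is of class $C^\alpha$ and nowhere zero on $\cT$;
\item[(iii)] every vortex line is closed and isotopic in $\cT$ to a component of $L'$.
\end{itemize}
The meridional sections of the tubes can be taken arbitrarily small compared with their mutual distances.
\end{theo}

As in Kelvin's picture, these flows are steady in a moving frame. The three auxiliary tubes are essential to our proof. They carry larger circulations than the tubes of $L$ and are linked with them. We do not know whether they can be removed for every $L$.

Our starting point is the desingularization of the Thomson polygon by Garc\'ia \cite{Garcia}, which follows Hmidi and Mateu \cite{HM}; see also \cite{HW}. There, each vortex of a choreography becomes a small patch, the rescaled equation is linearized at the disc, and a free parameter absorbs the mode missed by the linearized operator. We apply this scheme to motions that are not rigid, in three steps.

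First, in a frame rotating about the axis of a ring of radius $R\gg1$, the fluid crosses the meridional planes at speed close to $\kappa R$. The angle along the ring then acts as a time $t$, and \eqref{steady} becomes a perturbation of the time dependent planar Euler equations. This analogy underlies Thomson's linked rings \cite{Thomson} and reduced magnetohydrodynamics \cite{Strauss}. A periodic motion of planar patches should therefore give tubes along a closed braid, and every link is a closed braid by Alexander's theorem \cite{Alexander}.

Second, we need enough periodic motions of point vortices. We perturb a translating pair by a weak third vortex, so that the separatrices split, as in \cite{RLW,Ziglin}. Passive particles can then wait in a queue near a stagnation point and leave it one at a time, returning on either side. These moves generate the whole braid group. That a chaotic flow may contain all links was discovered by Ghrist \cite{Ghrist}, see also Kin \cite{Kin}; here a direct argument is available.

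Third, the points must be replaced by patches. Contour dynamics leads to small divisors for periodic motions, and these were treated by KAM methods in \cite{GHH,HHM}. Instead, we parametrize the whole patch, leave its vorticity distribution unknown, and require every particle to be periodic. Closed lines were used to avoid small divisors by Lortz \cite{Lortz} and in \cite{DEG}, where they are forced by a reflection symmetry. Here they are imposed as an equation, and the boundary is free. The difficulty is that the disc is then infinitely degenerate, because of the Ptolemaic vortices of Abrashkin and Yakubovich \cite{AY}. For patches of size $\e$, we show that the strain of the other vortices shifts all the resonant frequencies of a patch by the same nonzero amount, to leading order $\e^2$. This gives a right inverse with no loss of derivatives.

Section \ref{sec-points} constructs the motions of point vortices. Section \ref{sec-2d} contains the planar desingularization and the linear theory. In Section \ref{sec-3d} we close the braid in $\R^3$ and prove Theorem \ref{main}.

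\section{Point vortex model}\label{sec-points}

The goal of this section is to include any given braid in a nondegenerate periodic motion of point vortices. We identify $\R^2$ with $\C$, so that $z\cdot w=\Re(\bar zw)$ and $\nabla^\perp=i\nabla$.

Fix $T>0$ and a permutation $p$ of $\{1,\dots,N\}$. A family $f=(f_1,\dots,f_N)$ of functions of $t$ is called \emph{periodic} if $f_j(t+T)=f_{p(j)}(t)$. We write $\langle f_j\rangle$ for the average over $t\in\R$. In a frame moving with velocity $iU$, vortices of circulations $2\pi\Gamma_j$ obey
\begin{equation}\label{pv}
\mathcal E_j(z):=\dot z_j-i\sum_{k\ne j}\frac{\Gamma_k}{\bar z_j-\bar z_k}+iU=0.
\end{equation}
We always assume
\begin{equation}\label{constraints}
\Gamma_{p(j)}=\Gamma_j,\qquad \sum_j\Gamma_j=0,\qquad U\in\R\setminus\{0\}.
\end{equation}
A vortex with $\Gamma_j=0$ is a passive particle. The linearized operator and the strain are
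\[
(\cL x)_j=\dot x_j+i\sum_{k\ne j}\Gamma_k\frac{\bar x_j-\bar x_k}{(\bar z_j-\bar z_k)^2},\qquad s_j=\sum_{k\neq j}\frac{\Gamma_k}{(z_j-z_k)^2}.
\]

\begin{defi}
A nonconstant periodic solution of \eqref{pv} without collisions is nondegenerate if no $s_j$ vanishes identically and the periodic solutions of $\cL x=0$ are exactly the elements of $K=\operatorname{span}_\R\{1,i,\dot z\}$.
\end{defi}

Set $[f,v]=\sum_j\Gamma_j\int_0^T\Im(\bar v_jf_j)\,dt$. For $v\in K$, define $b(v)_j=iv_j/\Gamma_j$ if $\Gamma_j\ne0$, and $b(v)_j=0$ otherwise.

\begin{lem}\label{lem-pv}
Let $z$ be nondegenerate, with $\Gamma_j\dot z_j\not\equiv0$ for some $j$. Then $[b(\cdot),\cdot]$ is positive definite on $K$, and $\cL x+b(v)=f$ has a periodic solution $x$, with $v\in K$, for each continuous periodic $f$. Moreover, $z$ persists as a nondegenerate solution under small changes of the $\Gamma_j$ that respect \eqref{constraints}.
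\end{lem}

\begin{proof}
We have $[b(v),v']=\sum_{\Gamma_j\neq0}\int_0^Tv_j\cdot v_j'\,dt$. This is positive definite because $\langle\dot z_j\rangle=0$.

Any periodic path $y$ without collisions satisfies
\begin{equation}\label{noether}
[\mathcal E(y),1]=[\mathcal E(y),i]=[\mathcal E(y),\dot y]=0.
\end{equation}
Indeed, the three integrands are time derivatives of linear combinations of the components of $\sum\Gamma_jy_j$ and of $\sum_{j<k}\Gamma_j\Gamma_k\log|y_j-y_k|$. Differentiating at $z$ gives $[\cL x,v]=0$ for $v\in K$. Since $\cL$ has index zero and a kernel of dimension three, $b(K)$ is a complement of its range.

Keep the map $b$ fixed and perturb the circulations. The Implicit Function theorem solves $\mathcal E(y)+b(v)=0$ with $y$ close to $z$. Then \eqref{noether} is an invertible homogeneous linear system for $v$, so $v=0$. The new kernel contains $1,i,\dot y$, and its dimension cannot exceed three.
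\end{proof}

The next proposition provides the three auxiliary vortices.

\begin{pro}\label{prop-three}
For some $\delta\in(0,1)$ there is a solution of \eqref{pv} with $\Gamma=(1-\delta,-1,\delta)$, $p=\mathrm{id}$ and period $T_0$, with the following properties.
\begin{itemize}
\item[(i)] It is nondegenerate for every $T\in T_0\N$.
\item[(ii)] The equation of a passive particle has a hyperbolic $T_0$--periodic trajectory $O$, along which the strain is not zero, and two transverse homoclinic trajectories $O^\pm$.
\item[(iii)] Near $O$ there is a smooth $T_0$--periodic chart $(x,y)$, $C^1$--close to a fixed rotation of $z-O(t)$, in which the local unstable and stable manifolds are the $x$ and $y$ axes. The trajectory $O^\pm$ leaves along $x>0$ and returns along $\pm y>0$, and the argument of $O^\pm-O$ changes in total by an amount close to $\pm\pi/2$.
\end{itemize}
\end{pro}

\begin{proof}
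\emph{Step 1: the three vortices.} Fix the conserved quantity $\sum\Gamma_jz_j=-2$ and use translating coordinates in which $z_2=1$. If $z_3=w$, then $z_1=-(1+\delta w)/(1-\delta)$. In these coordinates a passive particle has the stream function
\[
(1-\delta)\log|z-z_1|-\log|z-1|+\delta\log|z-w|-\Re\Big[z\Big(\frac{1-\delta}{1-z_1}+\frac{\delta}{1-w}\Big)\Big].
\]
It equals $\psi(z)+\delta\big(\log|z-w|+\psi_1(z,w)\big)+O(\delta^2)$, where $\psi_1$ is smooth for $z,w\ne\pm1$ and
\[
\psi(z)=\log|z+1|-\log|z-1|-\tfrac12\Re z .
\]
This is the classical flow of a vortex pair. It has two saddles $\pm i\sqrt3$, with exponents $\pm\lambda$ and orthogonal invariant directions. They are joined by the vertical segment, run upwards, and by the two halves of Kelvin's oval, run downwards. The left cell is filled by the closed orbits $w_E$ on which $\psi=-E<0$. Their period is analytic in $E$ and unbounded as $E\to0$, so its derivative has only isolated zeros. We take $E$ small, as required in Step 2, and not such a zero. Then we take $\delta$ small.

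The point $w$ solves an autonomous planar system. The Hamiltonian of the three vortices, minus a constant and divided by $\delta$, is a first integral of the form $\psi(w)+O(\delta)$. Thus $w_E$ continues to a closed orbit, with some period $T_0$. In the original frame $z_2$ has mean velocity $i/2+O(\delta)$. After a small rotation we get a periodic solution of \eqref{pv} with $U$ close to $1/2$.

Let $\mathsf M$ be the monodromy matrix of $\cL$. If $\delta=0$ and $\cL x=0$, then $x_1-x_2$ is constant and $\dot x_2=i(\bar x_1-\bar x_2)/4$. For periodic $x$ this forces $x_1=x_2$ to be constant. By the choice of $E$, the difference $x_3-x_2$ is then a multiple of $\dot w_E$. Hence $\ker(\mathsf M-I)$ has dimension three, also for small $\delta>0$.

For $\delta>0$, the forms $x\mapsto\sum\Gamma_j\Im(\bar v_jx_j)$, with $v=1,i,\dot z$, are independent and conserved by the linearized flow. They vanish on $K$, since $\sum\Gamma_j=0$ and $\sum\Gamma_j\dot z_j=0$. Therefore $(\mathsf M-I)^2=0$, and $\mathsf M^q-I=q(\mathsf M-I)$ for all $q\in\N$. Finally, for $\delta=0$ we have $|s_1|=|s_2|=1/4$, and the strain at any other point $z$ is $-4z/(z^2-1)^2$. This proves (i). It also shows that the strain is not zero on the continuation $O$ of the saddle $-i\sqrt3$.

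\emph{Step 2: the separatrices cross.} Let $\ell$ be one of the three connections, going from the saddle $A$ to the saddle $B$. Its Melnikov function is
\[
M(\tau)=\int_\R\Re\frac{\dot\ell(t)}{\ell(t)-w_E(t+\tau)}\,dt+\int_\R\dot\ell(t)\cdot\nabla_z\psi_1(\ell(t),w_E(t+\tau))\,dt.
\]
We claim that $M$ takes both signs if $E$ is small. The second integral is bounded uniformly in $\tau$ and in small $E$.

Let $w_0$ be the connection from $B$ to $A$ in the boundary of the left cell. Choose the origin of time so that $w_E\to w_0$ locally uniformly. The orbit $w_E$ stays at distance at least $c\sqrt E$ from the saddles, and each passage near a saddle lasts $\lambda^{-1}\log(1/E)+O(1)$. Thus, for fixed $\tau$,
\[
|w_E(t+\tau)-B|\ge ce^{-\lambda t/2}\quad(t\ge0),\qquad |w_E(t+\tau)-A|\ge ce^{\lambda t/2}\quad(t\le0).
\]
The first integrand is therefore bounded by $Ce^{-\lambda|t|/2}$. Its integral converges, as $E\to0$, to the same expression $m(\tau)$ with $w_0$ in place of $w_E$.

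Now let $\tau\to-\infty$. The times $t\notin[0,|\tau|]$ contribute $O(1)$ to $m(\tau)$. For the other times,
\[
|\ell(t)-B|\asymp e^{-\lambda t},\qquad |w_0(t+\tau)-B|\asymp e^{\lambda(t-|\tau|)},
\]
and $|\ell(t)-w_0(t+\tau)|$ is comparable to the sum of these quantities, as the curves meet at a right angle. The integrand is then $\frac{d}{dt}\log|\ell-B|+O(e^{\lambda(2t-|\tau|)})$ on $[0,|\tau|/2]$, and $O(e^{\lambda(|\tau|-2t)})$ on $[|\tau|/2,|\tau|]$. Hence $m(\tau)=-\lambda|\tau|/2+O(1)$. The same argument at $A$ gives $m(\tau)\to+\infty$ as $\tau\to+\infty$. The claim follows.

The signed distance between the invariant curves of the period map $\mathsf P$ that continue $\ell$ is a nonvanishing multiple of $\delta M+O(\delta^2)$, see \cite[Section 4.5]{GH}. So it changes sign. These curves are analytic, and thus they cross at an isolated point.

\emph{Step 3: transversality.} The map $\mathsf P$ is analytic and preserves area. By Moser's theorem \cite{Moser}, near the upper saddle there are analytic coordinates in which
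\[
\mathsf P(X,Y)=(Xe^{g(XY)},Ye^{-g(XY)}),\qquad g(0)>0.
\]
Choose one half of the oval. We may assume that the segment arrives along $Y>0$ and that this half leaves along $X>0$. By Step 2, the quadrant $X,Y>0$ contains an analytic arc $C_1$ of the unstable curve of $O$ that ends on the $Y$ axis, and an analytic arc $C_2$ of the stable curve of $O$ that ends on the $X$ axis.

Parametrize both arcs by $I=XY$. Then $\log Y=a_1(I)$ on $C_1$ and $\log X=a_2(I)$ on $C_2$, where $a_1,a_2$ are analytic functions of a root of $I$. In particular $a_1',a_2'=o(1/I)$. The intersections of $\mathsf P^n(C_1)$ with $C_2$ are given by
\[
\log I+ng(I)-a_1(I)-a_2(I)=0.
\]
For large $n$ there is a root $I_n\asymp e^{-ng(0)}$, at which the derivative is $(1+o(1))/I_n\neq0$. It gives a transverse homoclinic trajectory, which follows the segment and then the chosen half of the oval.

We call it $O^+$ for the left half and $O^-$ for the right half. Straightening the local invariant manifolds of $O$, with the $x$ axis pointing upwards, we obtain (ii) and (iii).
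\end{proof}

\begin{pro}\label{prop-braid}
For every braid $\beta$ on $n\ge2$ strands there is a nondegenerate periodic solution of \eqref{pv}, with $N=n+3$ and all $\Gamma_j\ne0$, such that $p$ fixes $1,2,3$ and the other vortices trace $\beta$ during one period.
\end{pro}

\begin{proof}
Let $\sigma_k$ be the Artin generators, and set $d_k^\pm=\sigma_1^{\pm1}\cdots\sigma_{k-1}^{\pm1}$ for $2\le k\le n$. We have $\sigma_1^{\pm1}=d_2^\pm$ and $\sigma_k^{\pm1}=\sigma_{k-1}^{\mp1}\cdots\sigma_1^{\mp1}d_{k+1}^\pm$. By induction, every braid is a product of the $d_k^\pm$ with no inverses. Write $\beta$ as such a word, of length $q$ and containing $d_n^+$, and repeat the word periodically.

We read it as the history of a queue of $n$ strands. If the $m$--th letter is $d_k^\pm$, then at step $m$ the first strand departs and is inserted again in position $k$. Because of the letter $d_n^+$, every strand departs infinitely often. The order in the queue is the order of the next departures.

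Take a large $S\in2T_0\N$ and $T=qS$. To each strand we assign the following pseudo--trajectory. For $|t-mS|\le S/2$ it equals $O^\pm(t-mS)$ if the strand departs at step $m$ with sign $\pm$, and $O(t)$ otherwise. The jumps tend to zero as $S\to\infty$. The orbits of $O$, $O^+$ and $O^-$ form a compact hyperbolic set of $\mathsf P$. By the Anosov closing lemma \cite[Section 6.4]{KH}, our periodic pseudo--trajectories are uniformly $o(1)$--close to hyperbolic periodic trajectories. Choosing one for each cycle of $\beta$ and shifting it by multiples of $T$, we get a periodic family of distinct passive particles.

Let us identify their braid. Fix $D$ such that $O^\pm(t)$ lies well inside the chart for $|t|\ge D$. In the chart,
\[
\dot x=x\big(\lambda_1(t)+O(|x|+|y|)\big),\qquad \dot y=-y\big(\lambda_2(t)+O(|x|+|y|)\big),
\]
where $\lambda_1,\lambda_2$ are periodic and positive. Consider a strand with consecutive departures at steps $m<m'$. It stays in the chart for $mS+D\le t\le m'S-D$, and the integral of $|x|+|y|$ over this interval is bounded. Therefore
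\[
x\asymp e^{-\langle\lambda_1\rangle(m'S-t)},\qquad |y|\asymp e^{-\langle\lambda_2\rangle(t-mS)},
\]
with constants independent of $S$. For large $S$, the waiting strands are thus ordered by decreasing $x$ exactly as in the queue, and their projections to the $x$ axis do not cross.

For $|t-mS|\le D$, all the strands but the departing one lie in a disc of radius $o(1)$ about $O(t)$. The departing one stays at a fixed distance from this disc. By Proposition \ref{prop-three}(iii), its path is homotopic outside the disc to a path in the chart that first moves vertically to the side $\pm y>0$ and then moves horizontally to its new position. So it passes $k-1$ strands, all on the side $\pm y>0$. With the corresponding convention for crossings, this is $d_k^\pm$. The chart makes no turn as $t$ varies, and hence the braid is $\beta$.

The $n+3$ points form a nondegenerate solution. Indeed, let $x$ be a periodic solution of $\cL x=0$. After subtracting an element of $K$ we have $x_1=x_2=x_3=0$, by Proposition \ref{prop-three}(i). The other components then vanish by hyperbolicity. Their strain is not zero near $O$. We conclude by Lemma \ref{lem-pv}, giving each passive particle a small circulation and modifying $\Gamma_1$ so that the sum remains zero.
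\end{proof}

\section{Vortex patch braids for the planar Euler equations}\label{sec-2d}

In this section we replace the points by small patches. We construct an approximate solution and a right inverse of the linearized operator at it. From now on, $z$ is any nondegenerate periodic solution of \eqref{pv} with all $\Gamma_j\ne0$.

The $j$--th patch is the image of the unit disc $\D$ by a map $Z_j(\cdot,t)$, and its vorticity is $2\Gamma_j/\det DZ_j$. The planar Euler equations in the moving frame become
\begin{equation}\label{2d}
\partial_tZ_j=F_j(Z)-iU,\qquad F_j(Z)(a)=i\sum_{k=1}^N\Gamma_k\fint_\D\frac{da'}{\overline{Z_j(a)-Z_k(a')}}.
\end{equation}
The term $k=j$ is $i\Gamma_jB(Z_j)$, where $B(X)(a)=\fint_\D\big(\overline{X(a)-X(a')}\big)^{-1}da'$. Note that $B(\mathrm{id})=\mathrm{id}$.

We shall use the following fact of potential theory, see \cite[Chapter 7]{DLM}. If $Q$ is a smooth bounded domain and $f\in C^{k-1,\alpha}(\overline Q)$, with $k\ge1$, then the Newtonian potential of $f\mathbf 1_Q$ is $C^{k+1,\alpha}$ up to $\partial Q$ from both sides, with the corresponding estimate. The next consequence is of a classical type, and we include its proof.

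\begin{lem}\label{lem-pot}
Let $Q\subset\R^d$, $d=2,3$, be smooth, bounded and convex, and let $k\geq1$. The operator
\[
\mathcal K(X)f(a)=\int_Q\frac{X(a)-X(a')}{|X(a)-X(a')|^d}f(a')\,da'
\]
is bounded from $C^{k-1,\alpha}(\overline Q)$ to $C^{k,\alpha}(\overline Q)$. It depends analytically on $X$, with bounded derivatives, in a ball about the identity of $C^{k,\alpha}(\overline Q;\R^d)$.
\end{lem}

\begin{proof}
Apply a linear extension operator to $X-\mathrm{id}$, so that $X$ becomes a diffeomorphism of $\R^d$ equal to the identity outside a fixed ball. Let $\mathcal G$ be the fundamental solution of $\Delta$, and set $\phi(a)=\int_Q(\partial_m\mathcal G)(X(a)-X(a'))f(a')\,da'$ for $a\in\R^d$. A change of variables gives
\[
\dv(A\nabla\phi)=\dv(\mathbf 1_Qf\,DX^{-1}e_m),\qquad A=(\det DX)DX^{-1}DX^{-\top}.
\]
Therefore $\phi=\dv(\mathcal G*\Phi)$, where $\Phi=\mathbf 1_Qf\,DX^{-1}e_m-(A-I)\nabla\phi\in L^2$ solves
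\[
\Phi+(A-I)\nabla\dv(\mathcal G*\Phi)=\mathbf 1_Qf\,DX^{-1}e_m.
\]
Consider the fields supported in the fixed ball that are $C^{k-1,\alpha}$ on each side of $\partial Q$. The operator $(A-I)\nabla\dv\mathcal G*$ is small on this space and on $L^2$, and it is analytic in $X$. A Neumann series gives $\Phi$, and then $\phi|_Q$.
\end{proof}

Let us compute the derivative of $F$. Define
\[
\cA_{jk}\xi=\nabla_a\fint_\D\xi(a')\cdot\nabla_{a'}\log|Z_j(a)-Z_k(a')|\,da'.
\]
The operator $\cA_{jj}$ does not change if $Z_j$ is followed by a similarity. By Lemma \ref{lem-pot}, it is bounded on $C^{1,\alpha}$ and analytic in $Z_j\in C^{2,\alpha}$ near the identity.

\begin{lem}\label{lem-lin}
If $Y_j=DZ_j\,\xi_j$, then
\[
dF_j(Z)Y=D\big(F_j(Z)\big)\xi_j+\frac{DZ_j}{\det DZ_j}\Big(i\sum_k\Gamma_k\cA_{jk}\xi_k\Big).
\]
\end{lem}

\begin{proof}
Let $\Pi=\sum_k\Gamma_k\fint\log|Z_j(a)-Z_k(a')|\,da'$ and $H=-iF_j(Z)$. Then $\nabla\Pi=DZ_j^\top H$, so $DH^\top DZ_j$ is symmetric. Differentiating under the integral sign, the variation $\Pi'$ in the direction $Y$ satisfies $\nabla\Pi'=\nabla(Y_j\cdot H)+\sum_k\Gamma_k\cA_{jk}\xi_k$. It also satisfies $\nabla\Pi'=DY_j^\top H+DZ_j^\top H'$. Hence $H'=DH\,\xi_j+DZ_j^{-\top}\sum_k\Gamma_k\cA_{jk}\xi_k$. It remains to use $iM^{-\top}=Mi/\det M$ for $2\times2$ matrices.
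\end{proof}

Every field $\xi\in C^{k,\alpha}(\overline\D)$, $k\geq1$, splits uniquely as
\[
\xi=\nabla f+i\nabla g+h,\qquad h=\sum_{n\ge1}h_n\bar a^{\,n-1},
\]
where $f,g$ are real and vanish on $\partial\D$. Indeed, one solves $\Delta(f+ig)=2\partial_a\xi$. The three projections $P_1,P_2,P_3$ are bounded by the Schauder estimates. Integration by parts gives $\cA_{jk}P_2=0$, and $P_2\cA_{jk}=0$ because $\cA_{jk}\xi$ is a gradient.

The block $P_3\cA_{jk}P_3$ depends only on the values of the kernel $\log|Z_j(a)-Z_k(a')|$ on $\partial\D\times\partial\D$. To compute it, integrate the kernel against $\frac1\pi\Re(h\bar a')\,d\theta'$, extend harmonically in $a$, and take the gradient. Kernels depending on one variable give zero, while for $m,n\ge1$
\begin{equation}\label{rule}
\log|a-a'|\ \text{ gives }\ h\mapsto-h,\qquad \Re(c\,a^ma'^n)\ \text{ gives }\ h\mapsto m\,\bar c\,\bar h_n\,\bar a^{\,m-1}.
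\end{equation}
In particular, at the identity the operator $\cA_{jj}$ equals $\cA_0=-2P_1-P_3$, and $dB(\mathrm{id})=I+\cA_0$.

We now fix the scales. Let $\nu_j=1$ if $\Gamma_j>0$ and $\nu_j=-2$ if $\Gamma_j<0$. For small $\e$ with $\e^{-2}\in(2\pi/T)\N$, set
\[
\Omega_j=\nu_j\e^{-2},\qquad \e_j=\sqrt{\Gamma_j/\Omega_j},\qquad \mathsf e_j(t)=\bar s_j(t)/\nu_j.
\]
A circular patch of radius $\e_j$ turns at angular velocity $\Omega_j$, hence a whole number of times in one period. Constants in this section do not depend on $\e$.

\begin{pro}\label{prop-app}
There are $v^\e\in K$ and smooth periodic families $z^\e=z+O(\e)$ and $\zeta$, with $\fint_\D\zeta_j=0$, such that $Z_j^\e=z_j^\e(t)+\e_j\zeta_j(e^{i\Omega_jt}a,t)$ satisfies
\[
\mathcal R:=\partial_tZ^\e-F(Z^\e)+iU+b(v^\e),\qquad\sup_t\|\mathcal R(t)\|_{C^3}\le C\e^{13}.
\]
Moreover, for some smooth real periodic family $\chi_j(t)$ and with remainders in any $C^k(\overline\D\times\R)$,
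\begin{gather}
\zeta_j=a+\e^2\big(i\chi_ja+\mathsf e_j\bar a\big)+O(\e^3),\label{zeta}\\
\det D\zeta_j=J_j^0+O(\e^5),\qquad J_j^0:=1-2\e^4\langle|\mathsf e_j|^2\rangle.\label{jac}
\end{gather}
\end{pro}

\begin{proof}
We look for $Z_j=\hat z_j(t)+\e_j\hat\zeta_j(e^{i\varphi_j}a,t)$. Here $\varphi_j$ is real and radial in $a$, with $\partial_t\varphi_j=\Omega_j(1+\vartheta_j)$ and $\langle\vartheta_j\rangle=0$. The map $a\mapsto e^{i\varphi_j}a$ preserves area. Set
\[
V_j=i\sum_{k\ne j}\Gamma_k\fint_\D\frac{da'}{\overline{\hat z_j-\hat z_k+\e_j\hat\zeta_j(a)-\e_k\hat\zeta_k(a')}},\qquad J_j=\det D\hat\zeta_j,
\]
and denote the angular average by $\langle\cdot\rangle_\theta$. With an additional real radial unknown $\mu_j(a,t)$, consider the system
\begin{gather}
\dot{\hat z}_j-\fint V_j+iU+b(v)_j=0,\label{fa}\\
(1+\vartheta_j)\partial_\theta\hat\zeta_j-iB(\hat\zeta_j)+\mu_ja+\frac{\e^2}{\nu_j}\Big(\partial_t\hat\zeta_j-\frac{V_j-\fint V_j}{\e_j}\Big)=0,\label{fb}\\
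\partial_t\langle J_j\rangle_\theta=0.\label{fc}
\end{gather}
We require $\fint\hat\zeta_j=0$. Then the left side of \eqref{fb} has zero mean on $\D$. If $\mu=0$, equations \eqref{fa}--\eqref{fb} are \eqref{2d} with the extra term $b(v)$.

\emph{Formal solution.} At $\e=0$ the system is solved by $\hat z=z$, $\hat\zeta_j=a$ and $v=\vartheta=\mu=0$. The linearization of \eqref{fa} is $\cL x+b(v)$, which is onto. For a variation $\eta=\nabla f+i\nabla g+h$ of $\hat\zeta_j$, with $h(0)=0$, the linearizations of \eqref{fb} and \eqref{fc} are
\[
\nabla\partial_\theta f+i\nabla(\partial_\theta g+2f)+\partial_\theta h+(\mu+i\vartheta)a,\qquad \partial_t\langle\dv\eta\rangle_\theta.
\]
The parts of $f,g,h$ with zero angular average are found by inverting $\partial_\theta$. Take the radial part of $g$ equal to zero, and write the gradient of the radial part of $f$ as $\varrho a$. It remains to prescribe $\mu+i(\vartheta+2\varrho)$ and $\partial_t\dv(\varrho a)$, the latter with zero time average. The map $\varrho\mapsto\dv(\varrho a)$ is a bijection of smooth radial functions. So the second condition gives $\varrho-\langle\varrho\rangle$, and then the first one gives $\mu$, $\langle\varrho\rangle$ and $\vartheta$.

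Thus the linearization is onto in the class of smooth periodic families. By Lemma \ref{lem-pot}, the system can be solved order by order in formal power series of $\e$. Since $(V_j-\fint V_j)/\e_j=-i\bar s_j\bar a+O(\e)$, we find
\[
\hat\zeta_j=a+\e^2\mathsf e_j\bar a+O(\e^3),\qquad \vartheta_j,\mu_j=O(\e^3).
\]

\emph{Two identities.} We drop the index $j$ and set
\[
\{G\}=G_a\overline{\hat\zeta_a}-G_{\bar a}\overline{\hat\zeta_{\bar a}}=J\,\big(\partial_z(G\circ\hat\zeta^{-1})\big)\circ\hat\zeta.
\]
The field $iB(\hat\zeta)\circ\hat\zeta^{-1}$ is divergence free with curl $2/J$, and $V\circ\hat\zeta^{-1}$ is antiholomorphic. Hence $\{iB(\hat\zeta)\}=i$ and $\{V\}=0$. Also $2\Re\{G\}=\dv(\adj(D\hat\zeta)G)$, where $\adj M=(\det M)M^{-1}$. Applying $\Re\{\cdot\}$ to \eqref{fb} yields
\[
(1+\vartheta)\partial_\theta J+\nu^{-1}\e^2\partial_tJ+\dv\big(\mu\adj(D\hat\zeta)a\big)=0.
\]
Take the angular average and use \eqref{fc}. The first nonzero coefficient $\mu_n$ of $\mu$ would satisfy $\dv(\mu_na)=0$, which is impossible. So $\mu=0$. By induction on the order, $J$ is then radial and independent of $t$.

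For the imaginary part, we use
\[
\{\partial_\theta\hat\zeta\}=i\big(J+2|\hat\zeta_{\bar a}|^2\big)+\overline{\hat\zeta_a}\,\partial_\theta\hat\zeta_a-\overline{\hat\zeta_{\bar a}}\,\partial_\theta\hat\zeta_{\bar a}.
\]
The last two terms have angular average $O(\e^6)$. Moreover $\{\vartheta\partial_\theta\hat\zeta\}=\frac i2\dv(\vartheta a)+O(\e^5)$ and $\e^2\{\partial_t\hat\zeta\}=O(\e^5)$. Therefore
\[
J+2\e^4|\mathsf e|^2+\tfrac12\dv(\vartheta a)=1+O(\e^5).
\]
Averaging in time gives $J=J^0+O(\e^5)$, and then $\vartheta=-2\e^4(|\mathsf e|^2-\langle|\mathsf e|^2\rangle)+O(\e^5)$.

Finally, truncate the series at a high order and choose $\varphi_j-\Omega_jt$ with zero time average. This function is $\e^2\chi_j(t)+O(\e^3)$. The map $\zeta_j(a,t)=\hat\zeta_j(e^{i(\varphi_j-\Omega_jt)}a,t)$ has the stated properties.
\end{proof}

Let us introduce the function spaces. For $\gamma\in\{\alpha/2,\alpha\}$, let $\cY_\gamma$ be the space of periodic families $G$, continuous in $t$ with values in $C^{1,\alpha/2}(\overline\D)$, such that
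\[
\|G\|_\gamma=\max_j\sup_t\|G_j(t)\|_{C^{1,\gamma}(\overline\D)}<\infty.
\]

\begin{pro}\label{prop-inv}
For small $\e$ there is a linear map $G\mapsto(Y,q,v)$ on $\cY_{\alpha/2}$ such that
\begin{equation}\label{linear}
\partial_tY_j-dF_j(Z^\e)Y+e^{i\Omega_jt}\nabla q_j+b(v)_j=G_j.
\end{equation}
Here $Y$ is periodic, $v\in K$, and the $q_j=q_{p(j)}$ are real, independent of $t$ and zero on $\partial\D$. For both values of $\gamma$,
\[
\|Y\|_\gamma+\|\partial_tY\|_\gamma+\|\nabla q\|_\gamma+|v|\le C\e^{-4}\|G\|_\gamma.
\]
\end{pro}

\begin{proof}
All the constructions below are linear and independent of $\gamma$, which we omit. We use repeatedly that a right inverse up to a relative error $O(\e)$ can be corrected by a Neumann series, with the same bounds.

\emph{Step 1: reduction.} Put $M_j=DZ_j^\e/\e_j=e^{i\Omega_jt}(I+O(\e^2))$ and $Y_j=M_j\xi_j$. Multiply \eqref{linear} by $\adj M_j$ and use Lemma \ref{lem-lin} and \eqref{jac}. With $S_j=\adj(M_j)G_j$, we obtain
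\begin{equation}\label{model}
J_j^0\partial_t\xi_j-i\Omega_j(\cA\xi)_j+\nabla q_j+e^{-i\Omega_jt}b(v)_j=S_j,\qquad(\cA\xi)_j=\sum_k\frac{\Gamma_k\e_j}{\Gamma_j\e_k}\cA_{jk}\xi_k,
\end{equation}
up to terms bounded by $C\big(\e^5\|\partial_t\xi\|+\e^{12}\|\xi\|+\e^2\|\nabla q\|+\e^2|v|\big)$. So it suffices to solve \eqref{model} with
\begin{equation}\label{bounds}
\e^2\|\xi\|+\e^4\|\partial_t\xi\|+\|\nabla q\|+|v|\le C\|S\|.
\end{equation}

For $k=j$, the operator $\cA_{jj}$ is the one associated with the map
\begin{equation}\label{rotated}
e^{-i\Omega_jt}\zeta_j(e^{i\Omega_jt}a,t)=a+\e^2\big(i\chi_ja+\mathsf e_je^{-2i\Omega_jt}\bar a\big)+O(\e^3).
\end{equation}
For $k\ne j$, we expand the kernel and drop the terms that depend on one variable. What remains is
\begin{equation}\label{inter}
\sum_{m,n\ge1}\e^{m+n}\Re\big(c_{mn}(t)\zeta_j^m\zeta_k^n\big),\qquad \e^2c_{11}=\frac{\e_j\e_k}{(z^\e_j-z^\e_k)^2},
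\end{equation}
where $\zeta_j$ and $\zeta_k$ are evaluated at $e^{i\Omega_jt}a$ and $e^{i\Omega_kt}a'$. In particular $\cA=\cA_0+O(\e^2)$.

\emph{Step 2: the boundary waves.} Let $H=P_3\cA P_3$. We claim that, for $S=P_3S$, the equation
\begin{equation}\label{kelvin}
J_j^0\partial_th_j-i\Omega_j(Hh)_j+e^{-i\Omega_jt}b(v)_j=S_j
\end{equation}
has a solution with $\e^2\|h\|+\e^4\|\partial_th\|+|v|\le C\|S\|$.

Write $h_j=e^{-i\Omega_jt}y_j$, multiply the equation by $e^{i\Omega_jt}$, and let $y^c$ be the value of $y$ at $a=0$. Consider a kernel $\Re(c\,a^ma'^n)$ evaluated at $(e^{i\Omega_jt}a,e^{i\Omega_kt}a')$. By \eqref{rule}, in the new variables it sends the $n$--th coefficient $y_{k,n}$ of $y_k$ to
\begin{equation}\label{phase}
m\,\bar c\,e^{-i((m-1)\Omega_j+(n-1)\Omega_k)t}\,\bar y_{k,n}\,\bar a^{\,m-1}.
\end{equation}
We compute $H$ up to $O(\e^5)$.

For $k=j$, write $\zeta_j$ as the real linear map in \eqref{zeta} plus $\eta=O(\e^3)$. By analyticity, $\eta$ only enters through the derivative at the identity, up to $O(\e^5)$. Apart from a constant, the resulting kernel on $\partial\D\times\partial\D$ is
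\[
\log|a-a'|+\log\Big|1-\frac{\e^2\mathsf e_j}{1+i\e^2\chi_j}\,\bar a\bar a'\Big|+\Re\frac{\eta(a)-\eta(a')}{a-a'}.
\]
The second term is $-\e^2\Re(\bar{\mathsf e}_jaa')$, plus terms $\Re(c\,a^ma'^m)$ with $m\le2$ and $c=O(\e^4)$, plus $O(\e^6)$. The third one is an absolutely convergent sum of terms $\Re(c\,a^ma'^n)$ with $m,n\ge0$, as one sees from the Fourier series of $\eta$. The frequency in \eqref{phase} is $(m+n-2)\Omega_j$. For $m,n\geq1$ it vanishes only if $m=n=1$.

For $k\ne j$, the first term of \eqref{inter} is $\e_j\e_k\Re\big(aa'/(z_j-z_k)^2\big)$, plus a real bilinear kernel of size $O(\e^3)$, plus $O(\e^5)$. Bilinear kernels only see $y^c$. In the terms with $m+n\in\{3,4\}$ we may replace $\zeta$ by the identity. Their frequencies are not zero, because $\nu_j+\nu_k\ne0$. The other terms are $O(\e^5)$.

After multiplication by $-i\Omega_j$, the two leading terms with $m=n=1$ give exactly $(\cL-\partial_t)y^c$. Hence \eqref{kelvin} takes the form
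\begin{equation}\label{kelvin2}
\cL y^c+b(v)+(\partial_t+i\Lambda)(y-y^c)+\cN(t,\e^{-2}t)y+\mathcal Q y=\tilde S,\qquad \tilde S_j=e^{i\Omega_jt}S_j.
\end{equation}
Here $\Lambda$ is diagonal, with entries
\[
\Lambda_j=\Omega_j(1-J_j^0)=2\nu_j\e^2\langle|\mathsf e_j|^2\rangle\neq0,
\]
and $\|\mathcal Qy\|\le C(\e\|y^c\|+\e^3\|y\|+\e^4\|\partial_ty\|)$. The operator $\cN(t,\tau)$ collects the terms of nonzero frequency. It is continuous and $2\pi$--periodic in $\tau$, and $\|\cN\|+\|\partial_t\cN\|\le C\e$. Its average in $\tau$ is zero, since this is true for each entry \eqref{phase}.

First solve \eqref{kelvin2} without $\cN$ and $\mathcal Q$. For $y^c$ and $v$ we use Lemma \ref{lem-pv}. For $y-y^c$ we use variation of constants, noting that $|1-e^{i\Lambda_jn_jT}|\ge c\e^2$ if $n_j$ is the length of the cycle of $j$. This gives
\[
\e^2\|y\|+\|y^c\|+\|\partial_ty\|+|v|\le C\|S\|.
\]
Next let $\cN^\sharp(t)=\e^2\int_0^{t/\e^2}\cN(t,\tau)\,d\tau$. It preserves periodic families, it is $O(\e^3)$, and its derivative is $\cN(t,\e^{-2}t)+O(\e^3)$. Thus $(y-\cN^\sharp y,v)$ solves \eqref{kelvin2} up to an error $O(\e)\|S\|$. The claim follows.

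\emph{Step 3: the interior modes.} Write $\xi=\xi^1+\xi^2+h$ according to $P_1,P_2,P_3$. Then \eqref{model} reads
\begin{align*}
J_j^0\partial_t\xi_j^1+\nabla q_j&=P_1S_j,\\
J_j^0\partial_t\xi_j^2&=P_2S_j+i\Omega_jP_1\big(\cA(\xi^1+h)\big)_j,
\end{align*}
together with \eqref{kelvin} with source $P_3S_j+i\Omega_jP_3(\cA\xi^1)_j$. Assume $\|S\|=1$. The first equation gives $\nabla q_j=\langle P_1S_j\rangle$ and $\xi^1=\tilde\xi+\xi^0$, where $\tilde\xi=O(1)$ and the time average $\xi^0$ is still free. Both $P_3\cA P_1$ and $P_1\cA P_3$ are $O(\e^2)$. So, for $\xi^0=0$, Step 2 gives $h=O(\e^{-2})$ and $v=O(1)$, and the right side of the second equation is $O(\e^{-2})$.

We choose $\xi^0$ to cancel the time average of this right side. The term of order $\e^2$ in \eqref{inter} annihilates $\xi^0$, because $\fint\xi^0=0$. The infinitesimal rotation in \eqref{rotated} does not change $\cA_{jj}$. Therefore
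\[
i\Omega_jP_3(\cA\xi^0)_j=e^{2i\Omega_jt}A_j^+(t)+e^{-2i\Omega_jt}A_j^-(t)+O(\e)\|\xi^0\|,
\]
where $A^\pm$ and $\partial_tA^\pm$ are $O(\|\xi^0\|)$. The family
\[
\sum_\pm\frac{e^{\pm2i\Omega_jt}A_j^\pm}{i\Omega_j(1\pm2)}=O(\e^2)\|\xi^0\|
\]
solves \eqref{kelvin} for this source, with $v=0$, up to $O(\e)\|\xi^0\|$. Correcting it by Step 2, we get an exact solution $h^0=O(\e^{-1})\|\xi^0\|$. Consequently,
\[
\big\langle P_1\cA(\xi^0+h^0)\big\rangle=-2\xi^0+O(\e)\|\xi^0\|.
\]
Thus a suitable $\xi^0=O(1)$ makes the second equation solvable, with $\xi^2$ and $\partial_t\xi^2$ of size $O(\e^{-2})$. This proves \eqref{bounds}.
\end{proof}

\section{Vortex tubes for the three dimensional Euler equations}\label{sec-3d}

We now bend the planar motion around a large ring and solve \eqref{steady} exactly. Set $\kappa=2\pi/T$ and
\[
e_r=(\cos\kappa t,-\sin\kappa t,0),\qquad e_\parallel=(-\sin\kappa t,-\cos\kappa t,0).
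\]
The frame $(e_r,e_3,e_\parallel)$ is positively oriented. We use the coordinates
\[
x_R(z,t)=r\,e_r+(\Im z)\,e_3,\qquad r=R+\Re z,
\]
and identify $\C$ with the span of $e_r$ and $e_3$. A vector field is written $u=u_\perp+u_\parallel e_\parallel$. In particular, $V=iU-\kappa re_\parallel$.

Fix a small $\e$. Constants $C_\e$ may depend on it, but not on $R$. We call a pair $(Z,\rho)$ \emph{admissible} if $Z$ is periodic, $\rho\in\R$, and
\[
\|Z-Z^\e\|_\alpha+\|\partial_t(Z-Z^\e)\|_\alpha\le\e^7,\qquad \operatorname{Lip}_t(\partial_tZ)\le2R^{3/2},\qquad|\rho|\le\e^{14}.
\]
Here $\operatorname{Lip}_t$ is the Lipschitz constant in $t$ for the supremum norm in $a$. The parameter $\rho$ shifts the circulations to $\Gamma_j^\rho=\Gamma_j+\rho$, and $F^\rho$ denotes the corresponding operator \eqref{2d}.

The maps $X_j(a,t)=x_R(Z_j(a,t),t)$ parametrize a union $\cT$ of disjoint $C^{1,\alpha}$ solid tori. It is a tubular neighborhood of a link isotopic to the closed braid of $z$. Define $\omega=0$ outside $\cT$ and
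\begin{equation}\label{omega}
\omega\circ X_j=\frac{2\Gamma_j^\rho\,\partial_tX_j}{\kappa r\det DZ_j},\qquad\text{that is,}\qquad \int\omega\cdot\Phi\,dx=2\sum_j\Gamma_j^\rho\int_0^T\!\!\int_\D\Phi(X_j)\cdot\partial_tX_j\,da\,dt
\end{equation}
for every test field $\Phi$. Since the curves $X_j(a,\cdot)$ are closed, $\dv\omega=0$. Let $u$ be given by the Biot--Savart law, so that $\curl u=\omega$ and $u=O(|x|^{-2})$.

Even smooth homogeneous Calder\'on--Zygmund operators send $C^\alpha$ functions on a bounded $C^{1,\alpha}$ domain, extended by zero, to functions that are $C^\alpha$ on each side of the boundary \cite[Main Lemma]{MOV}. Hence $u\in L^2\cap W^{1,\infty}$, and $u$ is $C^{1,\alpha}$ in $\cT$.

Set $w=u-V$ and $W=\kappa r\,w_\perp/w_\parallel$. Equation \eqref{steady} says that $\partial_tX_j$ is parallel to $w$, that is,
\begin{equation}\label{3d}
\partial_tZ_j=W\circ X_j,\qquad W=\frac{u_\perp-iU}{1+u_\parallel/(\kappa r)}.
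\end{equation}
The following estimate shows that \eqref{3d} is a small perturbation of \eqref{2d}.

\begin{pro}\label{prop-bs}
Let $E_j=W\circ X_j-F_j^\rho(Z)+iU$. Uniformly over admissible pairs, as $R\to\infty$,
\[
\|E\|_\alpha+\|u_\parallel\circ X\|_\alpha\to0,\qquad \operatorname{Lip}_t(E)\le C_\e R.
\]
\end{pro}

\begin{proof}
Fix $j$ and $t_0$, and write $t=t_0+s/(\kappa R)$. Use Cartesian coordinates in $\C\times\R$ with origin $Re_r(t_0)$ and axes given by the frame at $t_0$. Then, for $|s|\le\pi R$,
\begin{gather*}
X_k(a,s)=\Big((R+\Re Z_k)\cos\frac sR-R+i\Im Z_k,\ (R+\Re Z_k)\sin\frac sR\Big),\\
u(x)=\sum_k\frac{\Gamma_k^\rho}{2\pi}\int_{-\pi R}^{\pi R}\int_\D\frac{\partial_sX_k\times(x-X_k)}{|x-X_k|^3}\,da\,ds.
\end{gather*}
We compare with the straight tubes $X_k^\infty(a,s)=(Z_k(a,t_0),s)$, $s\in\R$. Their velocity $u^\infty$ satisfies $u^\infty\circ X_j^\infty=(F_j^\rho(Z)(t_0),0)$.

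By admissibility, $\partial_sZ_k$ is $O(1/R)$ in $C^{1,\alpha}(\overline\D)$, and its Lipschitz constant in $s$ is $O(R^{-1/2})$. Therefore, for each fixed $l$,
\begin{equation}\label{close}
\|X_k-X_k^\infty\|_{C^{1,\alpha}(\overline\D\times[-l,l])}\le C_{\e,l}R^{-1/2}.
\end{equation}

Take a smooth cutoff in $s$, equal to one for $|s|\le\e_j$ and supported in $|s|<2\e_j$. Insert it in the term $k=j$, and call the resulting velocity $u^{\rm near}$. After a similarity and the change $s\to\e_js$, the map $X_j^\infty$ is $O(\e^2)$--close to the identity. Apply Lemma \ref{lem-pot} on a smooth convex domain $Q$ with $\D\times(-2,2)\subset Q\subset\D\times(-3,3)$. By \eqref{close}, $u^{\rm near}\circ X_j$ is bounded in $C^{1,\alpha}(\overline\D\times[-\e_j,\e_j])$, and it differs there by $O(R^{-1/2})$ from its straight counterpart.

For the rest $u^{\rm far}$, let $x$ belong to the cylinder $|z-z_j^\e(t_0)|\le2\e_j$, $|s|\le\e_j/2$. For large $R$, the remaining sources satisfy $|x-X_k(a,s)|\ge c_\e(1+|s|)$. So the integrands, and their first two derivatives in $x$, are bounded by $C_\e(1+|s|)^{-2}$. By \eqref{close}, $u^{\rm far}$ differs from its straight counterpart by at most $C_\e/l+C_{\e,l}R^{-1/2}$ in $C^2$ of the cylinder.

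Since $X_j=X_j^\infty$ at $s=0$, we obtain $\|u_\perp\circ X-F^\rho(Z)\|_\alpha+\|u_\parallel\circ X\|_\alpha\to0$, letting first $R$ and then $l$ tend to infinity. We have also shown that $|\partial_s(u\circ X_j)|\le C_\e$, and thus $|\partial_t(u\circ X_j)|\le C_\e R$. Formula \eqref{3d} for $W$ gives the result.
\end{proof}

We can now desingularize any nondegenerate periodic motion.

\begin{theo}\label{thm-braid}
Let $z$ be a nondegenerate periodic solution of \eqref{pv}--\eqref{constraints} with all $\Gamma_j\ne0$. For every small $\e$ with $\e^{-2}\in(2\pi/T)\N$ and every $R\ge R_0(\e)$, there is an admissible pair $(Z,\rho)$ whose velocity $u$ satisfies \eqref{steady}.
\end{theo}

\begin{proof}
\emph{Step 1: a fixed point.} Consider the set
\[
\mathcal C=\big\{(G,\rho):\ \|G\|_\alpha\le\e^{12},\ \operatorname{Lip}_t(G)\le R^{3/2},\ |\rho|\le\e^{14}\big\}.
\]
It is convex, and it is compact in $\cY_{\alpha/2}\times\R$ by the Arzel\`a--Ascoli theorem and interpolation. Given $(G,\rho)\in\mathcal C$, take $(Y,q,v)$ from Proposition \ref{prop-inv} and put $Z=Z^\e+Y$. Then $\|Y\|_\alpha+\|\partial_tY\|_\alpha\le C\e^8$. By \eqref{linear}, $\operatorname{Lip}_t(\partial_tY-G)\le C_\e$. So $(Z,\rho)$ is admissible for large $R$. Define
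\begin{align*}
G'&=-\mathcal R+\big(F(Z)-F(Z^\e)-dF(Z^\e)Y\big)+\big(F^\rho(Z)-F(Z)\big)+E,\\
\rho'&=\frac1{NUT}\sum_j\Gamma_j^\rho\int_0^T\!\!\fint_\D\Im E_j\,da\,dt.
\end{align*}
By Lemma \ref{lem-pot} and scaling, $F^\rho-F=O(|\rho|/\e)$ and $d^2F=O(\e^{-3})$. Propositions \ref{prop-app} and \ref{prop-bs} then give, as $R\to\infty$,
\[
\|G'\|_\alpha\le C\e^{13}+o(1),\qquad\operatorname{Lip}_t(G')\le C_\e R,\qquad\rho'=o(1).
\]
Thus $(G,\rho)\mapsto(G',\rho')$ sends $\mathcal C$ into itself.

This map is continuous. Indeed, convergence in $\mathcal C$ implies $C^1$ convergence of the embeddings $X_j$, by Proposition \ref{prop-inv} with $\gamma=\alpha/2$. The weakly singular integrals then converge pointwise, and compactness upgrades this to convergence in $\mathcal C$. By Schauder's theorem there is a fixed point. With $v^*=v+v^\e$, it satisfies
\begin{equation}\label{mult}
W\circ X_j-\partial_tZ_j=m_j,\qquad m_j:=e^{i\Omega_jt}\nabla q_j+b(v^*)_j.
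\end{equation}
It remains to show that $m=0$. We use that $w_\parallel=\kappa R+O(1)$ and $\nabla_zw_\parallel=O(1)$ on $\cT$.

\emph{Step 2: conservation of flux.} In the coordinates $(z,t)$, the equation $\dv w=0$ reads $\partial_tw_\parallel+\dv_z(w_\parallel W)=0$. Together with \eqref{mult}, it gives
\[
\partial_t\big((w_\parallel\circ X_j)\det DZ_j\big)=-\det DZ_j\,\big(\dv_z(w_\parallel\,m_j\circ Z_j^{-1})\big)\circ Z_j.
\]
Multiply by $q_j$, integrate over $\D\times[0,T]$ and sum in $j$. The left side disappears by periodicity. Integrating by parts in the term that contains $\nabla q_j$, we get
\[
\sum_j\iint w_\parallel\,\nabla q_j\cdot\adj(DZ_j)\big(e^{i\Omega_jt}\nabla q_j\big)=\sum_j\iint q_j\det DZ_j\;b(v^*)_j\cdot\nabla_zw_\parallel.
\]
The matrix on the left is $\e_j(I+O(\e^2))$. By the Poincar\'e inequality,
\begin{equation}\label{qbound}
\|\nabla q\|_{L^2}\le C_\e R^{-1}|v^*|.
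\end{equation}

\emph{Step 3: balance of forces.} By antisymmetry, $\sum_j\Gamma_j^\rho\fint F_j^\rho(Z)=0$. Also $\sum_j\Gamma_j^\rho=N\rho$. Hence the equation $\rho=\rho'$ says that
\begin{equation}\label{id1}
\sum_j\Gamma_j^\rho\int_0^T\!\!\fint_\D\Im m_j=0.
\end{equation}

Two more identities come from the symmetries. Let $\Xi$ be $e_3$ or $re_\parallel=-e_3\times x$. Since $\omega\times u=\dv(u\otimes u-\frac12|u|^2I)$ and $D\Xi$ is antisymmetric, the decay of $u$ gives $\int\Xi\cdot(\omega\times u)=0$. Moreover, $V\times\Xi$ is a constant multiple of $\nabla r^2$, so $\int\Xi\cdot(\omega\times V)=\int\omega\cdot(V\times\Xi)=0$. Thus $\int\Xi\cdot(\omega\times w)=0$. By \eqref{mult}, $w\circ X_j=\frac{w_\parallel}{\kappa r}(\partial_tX_j+m_j)$. Using \eqref{omega}, we find
\begin{equation}\label{id2}
\sum_j\Gamma_j^\rho\int_0^T\!\!\fint_\D w_\parallel\Re m_j=0,\qquad \sum_j\Gamma_j^\rho\int_0^T\!\!\fint_\D w_\parallel\Im\big(\overline{\partial_tZ_j}\,m_j\big)=0.
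\end{equation}

Divide \eqref{id2} by $\kappa R$, and note that $\fint\partial_tZ_j=\dot z_j+O(\e)$. Then \eqref{qbound}, \eqref{id1} and \eqref{id2} yield
\[
\big|[b(v^*),v']\big|\le(C\e+C_\e R^{-1})|v^*|,\qquad v'=1,\ i,\ \dot z.
\]
This form is positive definite by Lemma \ref{lem-pv}. Hence $v^*=0$ if $\e$ is small and $R$ is large, and $q=0$ by \eqref{qbound}. Therefore \eqref{3d} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Alexander's theorem \cite{Alexander}, $L$ is isotopic to the closure of a braid $\beta$, which we may take with at least two strands. Apply Proposition \ref{prop-braid} to $\beta$ or to its mirror image, according to the convention for crossings, so that the curves $t\mapsto x_R(z_j(t),t)$, $j\ge4$, form a copy of $L$. For $j=1,2,3$ these curves are closed braids with one strand, and hence they are unknotted.

Theorem \ref{thm-braid} gives a field $u\in L^2\cap W^{1,\infty}$ satisfying \eqref{steady}, which proves (i). Properties (ii) and (iii) follow from \eqref{omega}, the vortex lines being the curves $X_j(a,\cdot)$. Finally, the meridional sections of the tubes have diameter $O(\e)$, while their mutual distances are bounded below independently of $\e$.
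\end{proof}

\end{document}
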